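\documentclass[12pt,letterpaper]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Proof}{\smallskip\noindent\textit{\textbf{Proof}}\quad}
\newcommand{\Proofof}[1]{\smallskip\noindent\textit{\textbf{Proof of #1:}}\quad}
\newcommand{\QED}{\hfill\ensuremath{\blacksquare}\medskip}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\sgn}{\mathrm{sign}}

\title{Discount Shipping:\\
Approximate Transshipment in Linear Time on Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
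We give a randomized algorithm that approximates undirected transshipment
within a factor of $1+\eps$ in $\Oh(n/\eps^2)$ time on planar graphs, and more
generally on graphs that exclude a fixed minor. Edge lengths and demands are
arbitrary. On general graphs with polynomially bounded lengths, the same method
takes $\Oh(m\log^2 n/\eps^2)$ time. Earlier approximation schemes lose larger
polylogarithmic factors in both settings. Our starting point is the discounted
notion of stretch of Cohen, Miller, Pachocki, Peng and Xu. We lengthen each edge
by a small multiple of its discounted length in a single random tree. This barely
moves the optimum, and it lets us solve the instance by cancelling short cycles,
in time that is also governed by discounted stretch.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Transshipment, or uncapacitated minimum cost flow in an undirected graph, asks for
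the cheapest way to move given supplies to given demands when sending a unit along
an edge costs the length of that edge. It contains shortest paths and the earth
mover's distance as special cases. In the past decade it has become a main tool for
parallel and distributed shortest paths~\cite{BFKL21,Li20,ASZ20,RGHZL22} and for
geometric optimal transport~\cite{KNP19,FL23,ARSY24}. The approximation schemes in
these works share a plan~\cite{She17,Zuz23}. They build a coarse solver, usually a
linear operator, that is accurate within a factor $\alpha$ on every demand vector.
They then boost its accuracy with a first-order method.

Both halves of this plan cost logarithmic factors. For linear operators $\alpha$
must grow with $n$, even on the planar grid~\cite{NS07}. Boosting then makes about
$\alpha^2\eps^{-2}\log n$ passes over the graph. The question we take up is whether
this overhead is needed, or whether transshipment can be approximated in linear
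time. To our knowledge this was open even for planar graphs, where shortest paths
have long been computable in linear time~\cite{HKRS97}.

We settle the question for every proper minor-closed class.

\begin{theorem}
\label{thm:minor}
For every fixed $h$ there is a randomized algorithm with the following guarantee.
Given a connected simple $K_h$-minor-free graph on $n$ vertices with arbitrary
positive edge lengths, a demand vector $b$, and $\eps\in(0,1)$, it runs in
$\Oh(n/\eps^2)$ time and returns a flow that routes $b$ exactly. With probability
at least $2/3$, the cost of this flow is at most $1+\eps$ times the optimum.
\end{theorem}

On general graphs we do not reach linear time, but we bring the overhead down to two
logarithms.

\begin{theorem}
\label{thm:general}
On any connected graph with $n$ vertices, $m$ edges and lengths in $[1,\Delta]$, the
same guarantee can be achieved in $\Oh(m\log^2(n\Delta)/\eps^2)$ time.
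\end{theorem}

Keeping the cheapest of $\Oh(\log(1/\delta))$ independent runs lowers the failure
probability to $\delta$.

The idea behind both results comes from Cohen, Miller, Pachocki, Peng and
Xu~\cite{CMPPX14}. They measure a tree by the $p$\textsuperscript{th} power of its
stretch, for some $p<1$. With this discount, the contributions of different scales
form a geometric series, and the losses that compound in a bottom-up construction
are absorbed. They use this to build trees faster, for algorithms that are already
satisfied with discounted stretch. Transshipment does not look like such a problem,
since routing on a tree costs the full stretch. Our observation is that an
algorithm can decide how accurately to treat each edge. Treating highly stretched
edges coarsely makes both the error and the running time depend on discounted
stretch.

Section~\ref{sec:background} fixes notation. Section~\ref{sec:overview} describes
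the approach and defines scaffolds, the structures on which our solver runs. The
solver is analyzed in Section~\ref{sec:solver}. Section~\ref{sec:general} builds
scaffolds for general graphs from a top-down decomposition, and
Section~\ref{sec:minor} builds them bottom-up for minor-free graphs.

Our time bounds count operations in a real RAM, and we do not analyze bit
complexity. The algorithms are sequential and, unlike those based on boosting, do
not return a feasible dual solution. The constant in Theorem~\ref{thm:minor} is
very large, because we use exhaustive search on pieces of constant size. Linear
time on general graphs remains open.

\subsection{Related Works}

Orlin~\cite{Orl93} solves transshipment exactly in $\Oh(n\log n\,(m+n\log n))$
time. For polynomially bounded integer data, exact minimum cost flow takes
$m^{1+o(1)}$ time in general~\cite{CKLPPS22} and $n\log^{\Oh(1)}n$ time on planar
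graphs~\cite{DGGLPSY22}.

Sherman~\cite{She17} gave an approximation scheme that runs in
$m^{1+o(1)}/\eps^2$ time. Li~\cite{Li20} and Andoni, Stein and Zhong~\cite{ASZ20}
improved this to $m\log^{\Oh(1)}(n\Delta)/\eps^2$. Later work removed the
randomness~\cite{RGHZL22}, the dependence on $\Delta$~\cite{FL23}, and then
both~\cite{Fox23}. The exponents of the logarithms are large. For example, the
coarse solver of Fox~\cite{Fox23} has $\alpha=\Oh(\log^3 n)$, which enters the
running time squared and multiplies further logarithmic factors. Assadi et
al.~\cite{AJJST22} obtain $m\log^{\Oh(1)}n/\eps$, which is better than our bounds
when $\eps$ is small enough. The bound closest to linear that we know of is for
points of polynomial spread in $\mathbb{R}^d$, where Agarwal, Raghvendra, Shirzadian
and Yao~\cite{ARSY24} take $\Oh(n\eps^{-2d-5}\log n\,(\log\log n)^{2d+5})$ time.

Several of our ingredients have precedents. Kelner, Orecchia, Sidford and
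Zhu~\cite{KOSZ13} find electrical flows by cancelling the cycles of one low-stretch
tree. Chen et al.~\cite{CKLPPS22} analyze random trees against a fixed, unknown
optimal flow, as we do. Our inner loop is a relaxation method in the spirit of
Agmon~\cite{Agm54}, applied to a smoothed objective~\cite{Nes05}, and our outer loop
resembles cost scaling~\cite{GT90}. Contracting rooted low-stretch forests goes back
to Alon, Karp, Peleg and West~\cite{AKPW95} and to M\k{a}dry~\cite{Mad10}. Using the
sparsity of minors to make repeated contraction run in linear time goes back to
Cheriton and Tarjan~\cite{CT76}.

\subsection{Applications}

The optimum of a transshipment instance is the earth mover's distance between the
positive and negative parts of $b$, under the shortest path metric. So
Theorem~\ref{thm:minor} approximates this distance in linear time on planar
networks, on weighted pixel grids, and on the edge graphs of meshes of bounded
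genus. It also covers unbalanced transport, in which mass can be created or
destroyed at a positive price that depends on the vertex. This variant is modeled
by one extra vertex adjacent to all the others, which raises $h$ by one.

\section{Background}
\label{sec:background}

We allow parallel edges, and give each edge $a$ an arbitrary orientation and a
length $l_a>0$. A \emph{flow} $f$ is a real vector indexed by edges. It
\emph{routes} $b$ if its net outflow at each vertex $v$ is $b(v)$. We assume that
$b$ is nonzero and sums to zero. For positive edge weights $w$, a flow $f$, and a
set of edges $P$, we write
\[
w(f)=\sum_a w_a|f_a|,\qquad w(P)=\sum_{a\in P}w_a .
\]
The cost of $f$ is $l(f)$, and $\OPT$ is the least cost of a flow routing $b$. When
we add vertices to a graph, their demands are zero.

We identify a simple cycle $C$ with its signed indicator vector, for either
direction of traversal. Adding a multiple of $C$ to a flow does not change the
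demands that it routes. For a function $\phi$ on the vertices, $\nabla\phi_a$ is its
value at the tail of $a$ minus its value at the head. Then $\nabla\phi\cdot C=0$ for
every cycle $C$, and $\nabla\phi\cdot f=\phi\cdot b$ for every flow $f$ routing $b$.

The \emph{stretch} of an edge in a tree is the tree distance between its endpoints
divided by its length. Its \emph{$\ell_p$-stretch}~\cite{CMPPX14} is the
$p$\textsuperscript{th} power of the stretch.

\section{Overview}
\label{sec:overview}

A flow $f$ is optimal if there are slopes $\xi_a\in[-l_a,l_a]$ that satisfy
$\xi\cdot f=l(f)$ and sum to zero around every cycle. Our solver smooths the cost,
so that each flow determines its own slopes. It then pushes flow around any cycle
whose slopes are too far from summing to zero. Roughly speaking, enforcing this
condition up to an error $r$ on a cycle of length $d$ takes $(d/r)^2$ pushes in the
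amortized sense. There is no factor of $\log n$, because only cycles whose slopes
have changed are looked at again.

Now take a random tree, and an edge of length $l$ and stretch $\sigma$. The best
that one can hope for is a tail bound $\Pr[\sigma>x]=\Oh(1/x)$. If we allow the
error $\eps l$ on the cycle of this edge, the work is proportional to $\sigma^2$. If
we allow $\eps\sigma l$, the loss in cost is proportional to $\sigma$. The tail
bound gives a finite expectation to neither. If we allow $\eps\sigma^p l$, then
\[
\text{loss}\ \approx\ \eps\,\sigma^{p}\,l
\qquad\text{and}\qquad
\text{work}\ \approx\ \sigma^{2-2p}/\eps^2 .
\]
Both have finite expectation for $1/2<p<1$, and for $p=2/3$ both are given by the
$\ell_{2/3}$-stretch.

One difficulty is that the flow we compute depends on the tree, and could exploit
the edges on which errors are large. We prevent this by adding the allowed errors to
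the lengths. The loss is then measured only on an optimal flow, which is fixed
before the tree is drawn. A second difficulty is that tree cycles are long and share
edges. We break them into short cycles with auxiliary edges, which leads to the
following definition.

\begin{definition}
\label{def:scaffold}
A \emph{scaffold} is a connected multigraph $H$ with lengths $l_a>0$,
\emph{allowances} $r_a>0$, a spanning tree $T$, and a linear order on the non-tree
edges. Each non-tree edge $a$ has an integer \emph{rank} $\rk(a)\ge0$ and a
\emph{detour} $P_a$, which is a simple path in $H-a$ between the endpoints of $a$.
We require:
\begin{enumerate}
\item Every non-tree edge of $P_a$ precedes $a$ and has rank at least $\rk(a)$.
\label{sc:order}
\item $r(P_a)\le 0.9\,r_a$. \label{sc:allow}
\item $l(P_a)\le 2^{\rk(a)}r_a/4$. \label{sc:rank}
\end{enumerate}
Let $C_a$ be the cycle formed by $a$ and $P_a$. The \emph{width} of the scaffold is
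the largest number of edges in such a cycle. Its \emph{size} and \emph{work} are
\[
S=|V(H)|+\sum_{a\notin T}\bigl(1+\rk(a)\bigr),
\qquad
W=\sum_{a\notin T}\ \sum_{a'\in C_a}\Bigl(1+\bigl(l_{a'}/r_{a'}\bigr)^2\Bigr).
\]
\end{definition}

The solver runs in phases, in which all allowances are multiplied by a power of two
$\lambda$. We call a non-tree edge $a$ \emph{active} if $2^{\rk(a)}>\lambda$, and
\emph{idle} otherwise. Let $H_\lambda$ consist of $T$ and the active edges. By
Condition~\ref{sc:order}, the detour of an active edge lies in $H_\lambda$. The
purpose of Condition~\ref{sc:allow} is to let errors on the short cycles add up to
no more than the allowances.

\begin{lemma}
\label{lem:potential}
Suppose that a vector $\xi$ on the edges of $H_\lambda$ satisfies
$|\xi\cdot C_a|\le\lambda\,r(C_a)/20$ for every active edge $a$. Then there is a
function $\phi$ such that $|\xi_a-\nabla\phi_a|\le\lambda r_a$ for every edge $a$ of
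$H_\lambda$.
\end{lemma}

\Proof
Choose $\phi$ so that $\nabla\phi=\xi$ on $T$, and treat the active edges in order.
We have $(\xi-\nabla\phi)\cdot C_a=\xi\cdot C_a$, and the claim already holds on
$P_a$. Hence
\[
|\xi_a-\nabla\phi_a|\le\frac{\lambda\,r(C_a)}{20}+\lambda\,r(P_a)
\le\Bigl(\frac{1.9}{20}+0.9\Bigr)\lambda r_a\le\lambda r_a .
\]
\QED

The purpose of the ranks is to make early phases cheap. We begin with the flow on
$T$, which may be far from optimal, so many phases may be needed. In the minor-free
case few edges have high rank, and the early phases take sublinear time. The
resulting guarantee is as follows.

\begin{theorem}
\label{thm:solver}
There is a deterministic algorithm \textsc{Solve} that takes a scaffold $H$ of
constant width, demands $b$, and $\eps\in(0,1)$. Suppose that $\rho\ge1$ and that
some optimal flow $f^*$ in $H$ has $r(f^*)\le\rho\,\OPT$. Then \textsc{Solve}
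returns a flow routing $b$ of cost at most $(1+5\rho\eps)\OPT$, in time
$\Oh(S+\rho W/\eps^2)$. It does not need to know $f^*$ or $\rho$.
\end{theorem}

It remains to sample a scaffold of small size and work in which every original edge
$e$ has $\E[r_e]=\Oh(l_e)$. For general graphs, we let $r_e/l_e$ be the normalized
$\ell_{2/3}$-stretch of $e$ in a Bartal tree. For minor-free graphs, we repeatedly
contract random forests. Each round shrinks the graph by a constant factor $k$ and
stretches edges by an expected factor $\alpha=k^{o(1)}$. We discount round $j$ by
$\gamma^{-j}$, where $\alpha\ll\gamma\ll\sqrt k$. The loss $(\alpha/\gamma)^j$ and
the work $(\gamma^2/k)^j$ then both decrease geometrically.

\section{From Scaffolds to Flows}
\label{sec:solver}

We prove Theorem~\ref{thm:solver} in two steps. Section~\ref{subsec:cancel} gives
the routine that cancels cycles, and Section~\ref{subsec:scaling} applies it with
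decreasing allowances.

\subsection{Cancelling Short Cycles}
\label{subsec:cancel}

The routine is shown in Figure~\ref{fig:cancel}. It keeps a recorded slope
$\tilde\xi_a$ for each edge, and refreshes it only when the true slope has drifted.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{6in}
\noindent $f=\textsc{Cancel}(w,s,\mathcal C,f,\mu)$, where $w$ are weights, $s$ are
slacks, $\mathcal C$ is a family of cycles, $f$ is a flow, and $\mu>0$.
\begin{enumerate}
\item Let $d_a$ be the number of cycles of $\mathcal C$ through $a$. Set
$Z=\sum_a d_a(w_a/s_a)^2$ and $\theta=\mu/Z$.
\item For each edge with $d_a\ge1$, set $\tau_a=\theta d_aw_a/s_a^2$. Let $\xi_a$
denote $w_a\max\{-1,\min\{1,f_a/\tau_a\}\}$ for the current $f$. Set
$\tilde\xi_a:=\xi_a$.
\item While some $C\in\mathcal C$ has $|\tilde\xi\cdot C|>\frac34s(C)$:
\label{line:test}
\begin{enumerate}
\item Push: $f:=f-\sgn(\tilde\xi\cdot C)\,\dfrac{\theta}{2s(C)}\,C$.
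\item Refresh: for each $a\in C$ with $|\xi_a-\tilde\xi_a|>s_a/4$, set
$\tilde\xi_a:=\xi_a$.
\end{enumerate}
\item Return $f$.
\end{enumerate}
\end{minipage}}
\caption{Cancelling cycles with lazily recorded slopes}
\label{fig:cancel}
\end{figure}

\begin{lemma}
\label{lem:cancel}
Suppose that $0<s_a\le w_a$ for all edges, and that $\mathcal C$ is a nonempty
family of simple cycles with $\Oh(1)$ edges each. Started from a flow $f^0$,
\textsc{Cancel} returns a flow $f$ that routes the same demands, in time
\[
\Oh\left(Z\Bigl(1+\frac{\max\{0,\,w(f^0)-w(f)\}}{\mu}\Bigr)\right).
\]
Moreover, there is a vector $\xi$ such that $|\xi_a|\le w_a$ for all edges,
$|\xi\cdot C|\le s(C)$ for all $C\in\mathcal C$, and $\xi\cdot f\ge w(f)-\mu$.
\end{lemma}

\Proof
The algorithm never touches edges with $d_a=0$. For these edges define
$\xi_a=w_a\,\sgn(f_a)$. For the others, define
\[
\Phi_a(x)=
\begin{cases}
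w_ax^2/(2\tau_a)&\text{if }|x|\le\tau_a,\\
w_a(|x|-\tau_a/2)&\text{otherwise,}
\end{cases}
\]
and let $\Phi(f)$ be the sum of $\Phi_a(f_a)$ over them. Then $\xi_a=\Phi_a'(f_a)$,
and $\Phi_a'$ has Lipschitz constant $w_a/\tau_a=s_a^2/(\theta d_a)$. We also have
\[
w_a|x|-\tfrac12w_a\tau_a\le\Phi_a(x)\le w_a|x|,
\qquad
x\,\Phi_a'(x)\ge w_a|x|-\tfrac14w_a\tau_a,
\qquad
\sum_a w_a\tau_a=\theta Z=\mu .
\]
The last two relations give $\xi\cdot f\ge w(f)-\mu$ at all times. Whenever the test
on Line~\ref{line:test} is made, $|\xi_a-\tilde\xi_a|\le s_a/4$ for all edges with
$d_a\ge1$. So on termination $|\xi\cdot C|\le s(C)$ for every $C\in\mathcal C$.

We next count the pushes. When we push on $C$, the value $\xi\cdot C$ has the same
sign as $\tilde\xi\cdot C$, and its magnitude exceeds $s(C)/2$. With
$\eta=\theta/(2s(C))$, the push decreases $\Phi$ by at least
\[
\eta\,\frac{s(C)}2-\frac{\eta^2}2\sum_{a\in C}\frac{s_a^2}{\theta d_a}
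\ \ge\ \frac\theta4-\frac\theta8\cdot\frac{\sum_{a\in C}s_a^2}{s(C)^2}
\ \ge\ \frac\theta8 .
\]
As $\Phi\ge0$, the loop terminates. The total decrease of $\Phi$ is at most
$w(f^0)-w(f)+\mu/2$, and $\theta=\mu/Z$. So the number of pushes is within the
stated bound.

It remains to account for finding the cycles. We keep a doubly linked list of the
cycles that meet the condition on Line~\ref{line:test}. The setup takes
$\Oh(\sum_ad_a)=\Oh(Z)$ time. When $\tilde\xi_a$ is refreshed, we retest the $d_a$
cycles through $a$, in $\Oh(d_a)$ time. Before each refresh, $\xi_a$ has moved by
more than $s_a/4$ since it was last recorded. It therefore suffices to charge
$4d_a/s_a$ per unit of movement of $\xi_a$. A push on $C$ moves $\xi_a$ by at most
$\eta s_a^2/(\theta d_a)$ for each $a\in C$, so it is charged at most
\[
\sum_{a\in C}\frac{4d_a}{s_a}\cdot\frac{s_a^2}{2s(C)\,d_a}=2 .
\]
Thus each push takes constant amortized time.
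\QED

\subsection{Scaling the Allowances}
\label{subsec:scaling}

Write $\cost_\lambda(f)=l(f)+\lambda\,r(f)$. The solver is given in
Figure~\ref{fig:solve}. Edges only go from idle to active as $\lambda$ decreases,
and pushes use only the cycles of active edges. So during phase $\lambda$ the flow
is supported on $H_\lambda$.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{6in}
\noindent $f=\textsc{Solve}(H,b,\eps)$, where $H$ is a scaffold.
\begin{enumerate}
\item Let $f$ be the flow on $T$ that routes $b$. If $H=T$, return $f$.
\item Set $\lambda:=\max_a2^{\rk(a)}$.
\item While $\lambda>\eps/2$, run phase $\lambda$:
\begin{enumerate}
\item Set $\mu:=\min\{\lambda,1\}\cdot\cost_{2\lambda}(f)/8$.
\item If some edge is active, set
$f:=\textsc{Cancel}\bigl(l+2\lambda r,\ \lambda r/20,\ \{C_a:a\text{ active}\},\ f,\ \mu\bigr)$.
\item Set $\lambda:=\lambda/2$.
\end{enumerate}
\item Return $f$.
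\end{enumerate}
\end{minipage}}
\caption{The solver}
\label{fig:solve}
\end{figure}

We first check that nothing is lost by leaving out the idle edges.

\begin{lemma}
\label{lem:idle}
For every flow $f^*$ in $H$ there is a flow $f^\circ$ in $H_\lambda$ that routes the
same demands and has $\cost_{3\lambda}(f^\circ)\le\cost_{3\lambda}(f^*)$.
\end{lemma}

\Proof
For an idle edge $a$, Conditions~\ref{sc:allow} and~\ref{sc:rank} give
\[
l(P_a)+3\lambda\,r(P_a)\le(0.25+2.7)\lambda r_a\le l_a+3\lambda r_a .
\]
So moving the flow on $a$ to its detour does not increase $\cost_{3\lambda}$. Do
this for the idle edges from last to first. By Condition~\ref{sc:order}, an edge
that has been emptied never receives flow again.
\QED

The next lemma shows where the added lengths are used. They pay for the errors on
the computed flow, so that the right side involves only $f^*$.

\begin{lemma}
\label{lem:phase}
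Let $f$ be the flow at the end of phase $\lambda$. For every flow $f^*$ in $H$ that
routes $b$,
\[
\cost_\lambda(f)\le\cost_{3\lambda}(f^*)+\mu .
\]
\end{lemma}

\Proof
Take $f^\circ$ from Lemma~\ref{lem:idle}. If no edge is active, then $f$ and
$f^\circ$ are both the unique flow on $T$ that routes $b$, and we are done.
Otherwise take $\xi$ from Lemma~\ref{lem:cancel}, applied to $H_\lambda$, and $\phi$
from Lemma~\ref{lem:potential}. On $H_\lambda$ we have
$|\nabla\phi_a|\le|\xi_a|+\lambda r_a\le l_a+3\lambda r_a$. Since $f$ and $f^\circ$
both route $b$,
\[
\cost_{2\lambda}(f)-\mu
\le\xi\cdot f
\le\nabla\phi\cdot f+\lambda\,r(f)
=\nabla\phi\cdot f^\circ+\lambda\,r(f)
\le\cost_{3\lambda}(f^\circ)+\lambda\,r(f).
\]
Subtracting $\lambda\,r(f)$ from both sides gives the claim.
\QED

\Proofof{Theorem~\ref{thm:solver}}
We may assume $H\ne T$. We show that at the start of phase $\lambda$,
\begin{equation}
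\label{eq:invariant}
\OPT\le\cost_{2\lambda}(f)\le(1+9\rho\lambda)\OPT .
\end{equation}
The lower bound holds because $f$ routes $b$. In the first phase all non-tree edges
are idle, so the upper bound follows from Lemma~\ref{lem:idle} and
$\cost_{3\lambda}(f^*)\le(1+3\rho\lambda)\OPT$. Now suppose
that~\eqref{eq:invariant} holds at the start of phase $\lambda$. Whether or not
$\lambda\ge1$, we get
\[
\mu\le\frac{\lambda(1+9\rho)}8\OPT\le1.25\,\rho\lambda\,\OPT .
\]
By Lemma~\ref{lem:phase}, the phase ends with
$\cost_\lambda(f)\le(1+4.25\,\rho\lambda)\OPT$. This implies~\eqref{eq:invariant}
for $\lambda/2$. The last phase has $\lambda\le\eps$, which gives the bound on the
cost.

For the running time, we bucket the non-tree edges by rank and compute the initial
flow in $\Oh(S)$ time. We maintain $l(f)$ and $r(f)$ at constant cost per push, so
each $\mu$ takes constant time to compute. If $M_\lambda$ edges are active, the call
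to \textsc{Cancel} has
\[
Z=\sum_{a\text{ active}}\ \sum_{a'\in C_a}
400\Bigl(2+\frac{l_{a'}}{\lambda r_{a'}}\Bigr)^2
=\Oh\bigl(M_\lambda+W/\lambda^2\bigr).
\]
The quantity $w(f^0)-w(f)$ in Lemma~\ref{lem:cancel} is at most
$\cost_{2\lambda}(f^0)-\OPT$. For $\lambda\ge1$ this is at most $8\mu$. An edge $a$
is active in $\rk(a)$ of these phases, so together they take $\Oh(S+W)$ time. For
$\lambda<1$, the bounds in~\eqref{eq:invariant} show that it is at most
$9\rho\lambda\,\OPT\le72\rho\mu$. As $M_\lambda\le W$, such a phase takes
$\Oh(\rho W/\lambda^2)$ time. These times form a geometric series with sum
$\Oh(\rho W/\eps^2)$.
\QED

\section{Top-Down Scaffolds for General Graphs}
\label{sec:general}

Let $G=(V,E,l)$ have lengths in $[1,\Delta]$, and put
$I=\lceil\log_2(n\Delta)\rceil$. We sample a tree in Section~\ref{subsec:tree},
extend it to a scaffold in Section~\ref{subsec:fans}, and bring the flow back to $G$
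in Section~\ref{subsec:back}.

\subsection{The Tree}
\label{subsec:tree}

We use the standard probabilistic decomposition~\cite{Bar96,MPX13}, in the form
given in~\cite[Lemma~4.1]{CMPPX14}. There the diameter bound holds with high
probability. We resample until it holds, which at most doubles the probability of
cutting any edge.

\begin{fact}
\label{fact:partition}
There is a $\beta=\Oh(\log n)$, with $\beta\ge1$, such that for any $d>0$ we can
sample in expected $\Oh(m\log n)$ time a spanning forest of $G$ whose trees have
diameter at most $d$. The endpoints of each edge $e$ lie in different trees with
probability at most $\beta l_e/d$.
\end{fact}

Let $B_0$ be the forest with no edges, and let $B_I$ be a shortest path tree rooted
at its source. For $0<i<I$, sample $B_i$ with $d=2^i$ and root its trees
arbitrarily. In every $B_i$, each vertex is within distance $2^i$ of its root.

Call two vertices equivalent at level $i$ if they share a tree in each of
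$B_i,\dots,B_I$. The equivalence classes at level $i$ are the level-$i$ nodes of a
tree $T$, whose leaves we identify with $V$. Each node at level $i-1$ is joined to
the level-$i$ node containing it by an edge of length $2^{i+1}$. Given the forests,
bucket sorting builds $T$ in $\Oh(nI)$ time.

For an edge $e$, let $i_e\ge1$ be the level of the lowest common ancestor of its
endpoints. Then $\sigma_e=2^{i_e}/l_e$ is its stretch up to a constant factor. The
following bound is the geometric series calculation of~\cite{CMPPX14}.

\begin{lemma}
\label{lem:stretch}
For every edge $e$, we have $\E[\sigma_e^{2/3}]=\Oh(\beta^{2/3})$.
\end{lemma}

\Proof
If $i_e=i+1$, then the endpoints of $e$ are separated in $B_i$. This has probability
at most $\min\{1,\beta l_e/2^i\}$, a bound that also holds for $i=0$. Therefore
\[
\E[\sigma_e^{2/3}]\le\sum_{i\ge0}\Bigl(\frac{2^{i+1}}{l_e}\Bigr)^{2/3}
\min\Bigl\{1,\frac{\beta l_e}{2^i}\Bigr\}.
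\]
Each term is $\Oh(\beta^{2/3})$. The terms increase geometrically while
$2^i\le\beta l_e$, and decrease geometrically afterwards.
\QED

\subsection{Fans and Copies}
\label{subsec:fans}

The scaffold $H$ consists of $T$ and three kinds of non-tree edges. Fans split the
tree cycle of an edge into cycles with at most three edges. Copies let different
cycles use the same tree edge at different accuracies.

\paragraph{Original edges.}
Each $e=uv\in E$ keeps its length, and gets the allowance
\[
r_e=l_e\Bigl(1+(\sigma_e/\beta)^{2/3}\Bigr).
\]

\paragraph{Fan edges.}
For each $e=uv$, each $x\in\{u,v\}$ and each $1\le i\le i_e$, add an edge
$g_{e,x,i}$ from $x$ to its ancestor $x_i$ at level $i$. Its length is the tree
distance from $x$ to $x_i$, which is less than $2^{i+2}$. Its allowance is
\[
r_{e,i}=0.4\,r_e\,(3/4)^{i_e-i}.
\]
The detour of $e$ consists of $g_{e,u,i_e}$ and $g_{e,v,i_e}$. The detour of
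$g_{e,x,i}$ consists of $g_{e,x,i-1}$, which is omitted if $i=1$, and a copy of the
tree edge $x_{i-1}x_i$, where $x_0=x$. We \emph{request} that the allowance of this
copy be the power of two in $(r_{e,i}/20,\,r_{e,i}/10]$.

\paragraph{Copies.}
For each tree edge $t$, make one parallel edge of length $l_t$ for each distinct
allowance requested of it. The one with the smallest allowance is $t$ itself. Each
of the others has as its detour the copy with the next smaller allowance. A tree
edge with no requests lies on no detour, and gets allowance $1$.

\medskip
We order the copies first, by increasing allowance. The fan edges come next, by
increasing $i$, and the original edges come last. All lengths are $2^{\Oh(I)}$ and
all allowances are between $2^{-\Oh(I)}$ and $2^{\Oh(I)}$. So we can give all
non-tree edges one common rank, of order $I$, that satisfies
Condition~\ref{sc:rank}.

\begin{lemma}
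\label{lem:generalScaffold}
$H$ is a scaffold of width at most $3$ and size $\Oh(mI^2)$, and can be built in
expected $\Oh(mI^2)$ time. Its expected work is $\Oh(mI+m\beta^2)$, and
$\E[r_e]=\Oh(l_e)$ for every $e\in E$.
\end{lemma}

\Proof
Condition~\ref{sc:order} is clear from the order. The ratio $r(P_a)/r_a$ is $0.8$
for original edges, at most $0.75+0.1$ for fan edges, and at most $0.5$ for copies.
This gives Condition~\ref{sc:allow}. There are $\Oh(mI)$ fan edges and at most as
many copies, which bounds the size. Sampling the forests takes expected
$\Oh(mI\log n)$ time. Each requested power of two can be found in $\Oh(I)$ time, and
the requests can then be grouped by bucket sorting. The bound on $\E[r_e]$ follows
from Lemma~\ref{lem:stretch}.

It remains to bound the work. Each edge in the cycle of $g_{e,x,i}$ has a ratio of
length to allowance of
\[
\Oh\bigl(2^i/r_{e,i}\bigr)=\Oh\Bigl((2/3)^{i_e-i}\cdot2^{i_e}/r_e\Bigr).
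\]
In the cycle of $e$ itself, the ratios are $\Oh(1+2^{i_e}/r_e)$. Summing over $i$,
the cycles of $e$ and of its fans contribute $\Oh(I+(2^{i_e}/r_e)^2)$ to $W$. Each
copy lies on the cycle of at least one fan edge, and on at most two cycles made of
copies. So the cycles made of copies at most triple the total. Finally,
\[
\Bigl(\frac{2^{i_e}}{r_e}\Bigr)^2\le\frac{\sigma_e^2}{(\sigma_e/\beta)^{4/3}}
=\beta^{4/3}\sigma_e^{2/3},
\]
which has expectation $\Oh(\beta^2)$ by Lemma~\ref{lem:stretch}.
\QED

\subsection{Returning a Flow}
\label{subsec:back}

\begin{lemma}
\label{lem:back}
A flow in $H$ that routes $b$ can be converted in $\Oh(mI)$ time into a flow in $G$
that routes $b$ at no greater cost.
\end{lemma}

\Proof
Fan edges and copies have the same length as their detours. Moving their flow to
their detours, from last to first, leaves a flow on $E\cup T$ of no greater cost.

Map each level-$i$ node $x$ to the root $\pi(x)$ of the tree of $B_i$ that contains
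it. This map fixes the leaves. For an edge of $T$ from a node $y$ at level $i-1$ to
its parent $x$, pick a vertex $v\in y$. Walk from $\pi(y)$ to $v$ in $B_{i-1}$, and
then from $v$ to $\pi(x)$ in $B_i$. This walk has length at most
$2^{i-1}+2^i\le2^{i+1}$. So sending the flow of every tree edge along its walk gives
a flow in $G$ that routes $b$ at no greater cost. We do not trace the walks one at a
time. The total flow that they put on $B_i$ is determined by the net amounts at
their endpoints, and one pass from the leaves of $B_i$ to its roots computes it in
$\Oh(n)$ time.
\QED

\Proofof{Theorem~\ref{thm:general}}
Fix an optimal flow $f^*$ in $G$ before sampling. Since $H$ contains $G$,
Lemma~\ref{lem:back} shows that $f^*$ is also optimal in $H$.
Lemma~\ref{lem:generalScaffold} gives $\E[r(f^*)]=\Oh(\OPT)$, and it bounds the
expected work and construction time by $\Oh(mI^2)$. Apply Markov's inequality to
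these three quantities, each with failure probability $1/9$. With probability at
least $2/3$, the work and the construction time are $\Oh(mI^2)$, and
$r(f^*)\le\rho\,\OPT$ for an absolute constant $\rho\ge1$.

We run \textsc{Solve} with accuracy $\eps/(5\rho)$ and apply Lemma~\ref{lem:back}.
In the event above, this gives a flow of cost at most $(1+\eps)\OPT$ in
$\Oh(mI^2/\eps^2)$ time. If this time bound is exceeded, we stop and route $b$ on
any spanning tree.
\QED

\section{Bottom-Up Scaffolds for Minor-Free Graphs}
\label{sec:minor}

A top-down decomposition visits every edge at every scale, which we can no longer
afford. We instead shrink the graph by a constant factor in each round, without
regard to scale. Stretch then compounds from one round to the next, as it does
in~\cite{AKPW95}, and the discount absorbs this, as it does in~\cite{CMPPX14}.
Throughout this section, hidden constants may depend on $h$.

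\subsection{One Round of Contraction}

We need two structural facts. The bound on edges below is due to
Mader~\cite{Mad67}. The second statement follows by applying the separator theorem
of Alon, Seymour and Thomas~\cite{AST90} recursively, as in~\cite{LT80}.

\begin{fact}
\label{fact:minor}
There is a constant $c=c(h)\ge1$ such that every simple $K_h$-minor-free graph on
$n$ vertices has at most $cn$ edges. For every $L\ge1$, it also has a set of at most
$cn/\sqrt L$ vertices whose removal leaves components with at most $L$ vertices
each.
\end{fact}

\begin{fact}[\cite{AKPW95}]
\label{fact:akpw}
There is a function $A(N)=\exp(\Oh(\sqrt{\log N\log\log N}))$ such that every
connected weighted graph on at most $N$ vertices has a distribution over spanning
trees in which each edge has expected stretch at most $A(N)$.
\end{fact}

The first step is to choose the vertices that survive the round. The following lemma
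is proved by a standard greedy argument in Appendix~\ref{sec:roots}.

\begin{lemma}
\label{lem:roots}
For each integer $k\ge2$ there is an $L=\Oh(k^4)$ with the following property. Given
a simple $K_h$-minor-free graph $G$ on $n$ vertices, we can find a set $R$ of at
most $n/k$ vertices such that each component of $G-R$ has at most $L$ vertices. For
fixed $h$ and $k$ this takes $\Oh(n)$ time.
\end{lemma}

Our graphs are connected, so $R$ is nonempty if $n>L$. If $n\le L$, we instead let
$R$ be any single vertex. We call the vertices of $R$ \emph{roots}.

We now fix the constants. Let $\alpha=1+2A(L+1)$, and let $\gamma$ be the least
power of two that is at least $4\alpha$. Since $L=\Oh(k^4)$, we have
$\gamma=k^{o(1)}$. So we can choose the constant $k$ large enough that
\begin{equation}
\label{eq:constants}
4\alpha\le\gamma\qquad\text{and}\qquad2\gamma^2\le k .
\end{equation}

Consider a spanning forest $F$ in which each tree contains exactly one root. For an
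edge $e=uv$, let $F_e$ be the path in $F$ from $u$ to $v$ if they are in the same
tree. Otherwise, let $F_e$ be the union of the paths from $u$ and $v$ to their
roots. Put $\len(e)=l_e+l(F_e)$.

\begin{lemma}
\label{lem:forest}
In $\Oh(n)$ time we can sample such a forest so that, for every edge $e$, the set
$F_e$ has at most $L$ edges and $\E[\len(e)]\le\alpha l_e$.
\end{lemma}

\Proof
For each component $X$ of $G-R$, form a graph $G_X$ from $G[X]$ by adding one vertex
$z$ that stands for all of $R$. Each $u\in X$ with a neighbor in $R$ is joined to
$z$ by an edge that represents the shortest edge from $u$ to $R$. The graph $G_X$ is
connected and has at most $L+1$ vertices, so it has at most $N_0=(L+1)^{L-1}$
spanning trees.

Take the distribution from Fact~\ref{fact:akpw}, and round its probabilities down to
multiples of $1/(2N_0)$. At least half of the probability mass remains. Hence there
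is a nonempty multiset of at most $2N_0$ spanning trees over which each edge of
$G_X$ has average stretch at most $2A(L+1)$. We find one by exhaustive search, in
constant time, and pick a uniformly random tree $T_X$ from it.

Let $F$ consist of the edges of $G$ represented in the trees $T_X$. Each tree of $F$
contains exactly one root. If $e$ lies inside $X$, then $F_e$ corresponds to the
path in $T_X$ between its endpoints. If $e$ joins $u\in X$ to a root, then $F_e$
corresponds to the path in $T_X$ from $u$ to $z$, and $l_{uz}\le l_e$. If $e$ joins
two roots, then $F_e$ is empty. In each case $F_e$ has at most $L$ edges and
$\E[l(F_e)]\le2A(L+1)\,l_e$.
\QED

The \emph{contraction} of $G$ along $F$ is the following graph on $R$. Two roots are
adjacent if some edge $e$ of $G$ joins their trees. We write $\bar e$ for the
resulting edge, and its length is the minimum of $\len(e)$ over all such $e$. The
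minimizing edge $e$, together with $F_e$, is a path in $G$ between the two roots of
exactly this length. We say that this path \emph{realizes} $\bar e$. The contraction
is a connected simple minor of $G$, so it is again $K_h$-minor-free. It can be built
in $\Oh(n)$ time by bucket sorting the pairs of roots.

\subsection{Discounting the Rounds}

The construction is given in Figure~\ref{fig:bottomup}. We call the edges of $G_j$
the edges of \emph{level} $j$.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{6in}
\noindent $H=\textsc{BottomUp}(G)$, where $G$ is $K_h$-minor-free.
\begin{enumerate}
\item Set $G_0:=G$. For $j=0,1,\dots$, while $G_j$ has more than one vertex, choose
roots in $G_j$, sample a forest $F_j$ by Lemma~\ref{lem:forest}, and let $G_{j+1}$
be the contraction of $G_j$ along $F_j$.
\item Let $H$ have the vertices of $G$ and the edges of all the $G_j$, with parallel
edges kept distinct. Let $T=\bigcup_jF_j$.
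\item For each level $j$, from the highest to the lowest:
\begin{enumerate}
\item Give each $t\in F_j$ the allowance $r_t=\gamma^{-j}l_t$.
\item Append each other edge $e$ of $G_j$ to the order. Its detour consists of
$(F_j)_e$ and, if $e$ joins two different trees, $\bar e$. Set
\[
r_e=2\bigl(\gamma^{-j}\len(e)+r_{\bar e}\bigr),
\qquad\rk(e)=j\log_2\gamma+2,
\]
where $r_{\bar e}=0$ if $e$ lies within one tree.
\end{enumerate}
\item Return $H$.
\end{enumerate}
\end{minipage}}
\caption{Building a scaffold by repeated contraction}
\label{fig:bottomup}
\end{figure}

\begin{lemma}
\label{lem:minorScaffold}
\textsc{BottomUp} runs in $\Oh(n)$ time and returns a scaffold of width at most
$L+2$, size $\Oh(n)$ and work $\Oh(n)$.
\end{lemma}

\Proof
The forest $F_j$ attaches each vertex of $G_j$ to exactly one vertex of $G_{j+1}$,
and the last graph is a single vertex. So $T$ is a spanning tree. Each detour is a
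simple path with at most $L+1$ edges. The only non-tree edge that it can contain is
$\bar e$, which is one level higher. This gives Condition~\ref{sc:order}. For a
non-tree edge $e$ of level $j$ we have
\[
r(P_e)=\gamma^{-j}l\bigl((F_j)_e\bigr)+r_{\bar e}\le r_e/2,
\qquad
l(P_e)\le2\,\len(e)\le\gamma^jr_e=2^{\rk(e)}r_e/4 .
\]
These are Conditions~\ref{sc:allow} and~\ref{sc:rank}.

If $G_j$ has more than one vertex, then it has at most $n/k^j$ vertices, and by
Fact~\ref{fact:minor} at most $cn/k^j$ edges. Hence the running time is $\Oh(n)$,
and the size is $\Oh(\sum_j(j+1)n/k^j)=\Oh(n)$. Every edge $a$ of level $j$ has
$l_a/r_a\le\gamma^j$, and the cycle of a level-$j$ edge uses only levels $j$ and
$j+1$. By~\eqref{eq:constants},
\[
W\le\sum_{j\ge0}\frac{cn}{k^j}\,(L+2)\bigl(1+\gamma^{2j+2}\bigr)
=\Oh\Bigl(n\sum_{j\ge0}(\gamma^2/k)^j\Bigr)=\Oh(n).
\]
\QED

The image of an edge at level $j$ may have expected length as large as $\alpha^j$
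times its own. We now check that the discount makes up for this.

\begin{lemma}
\label{lem:allowance}
Condition on the forests $F_0,\dots,F_{j-1}$. Then every edge $e$ of $G_j$ has
$\E[r_e]\le4\alpha\gamma^{-j}l_e$.
\end{lemma}

\Proof
We use downward induction on $j$. For $j>\log_kn$ there are no edges of level $j$,
and so nothing to prove. Whether or not $e$ ends up in $F_j$, we have
$r_e\le2(\gamma^{-j}\len(e)+r_{\bar e})$. Condition further on $F_j$. If $\bar e$
exists, then its length is at most $\len(e)$. So the inductive hypothesis bounds the
conditional expectation of $r_{\bar e}$ by $4\alpha\gamma^{-j-1}\len(e)$, which is
at most $\gamma^{-j}\len(e)$ by~\eqref{eq:constants}. Averaging over $F_j$ and
using Lemma~\ref{lem:forest} gives
\[
\E[r_e]\le4\gamma^{-j}\,\E[\len(e)]\le4\alpha\gamma^{-j}l_e .
\]
\QED

\subsection{Returning a Flow}

\Proofof{Theorem~\ref{thm:minor}}
Fix an optimal flow $f^*$ in $G$, and let $H=\textsc{BottomUp}(G)$. Any flow in $H$
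can be brought back to $G$ as follows. From the highest level down, move the flow on
each edge of $G_{j+1}$ to the path of $G_j$ that realizes it. This preserves the
demands and does not increase the cost. It takes $\Oh(n)$ time, because each such
path has at most $L+1$ edges. As $H$ contains $G$, it follows that $f^*$ is also
optimal in $H$.

Lemma~\ref{lem:allowance} with $j=0$ gives $\E[r(f^*)]\le4\alpha\,\OPT$. So with
probability at least $2/3$ we have $r(f^*)\le\rho\,\OPT$ for the constant
$\rho=12\alpha$. We run \textsc{Solve} with accuracy $\eps/(5\rho)$. In this event,
Theorem~\ref{thm:solver} and Lemma~\ref{lem:minorScaffold} show that it returns a
flow of cost at most $(1+\eps)\OPT$ in $\Oh(n/\eps^2)$ time. We bring this flow back
to $G$. If the time bound is exceeded, we stop and route $b$ on any spanning tree.
\QED

\appendix

\section{Finding the Roots}
\label{sec:roots}

We remove the vertices of high degree, and then repeatedly peel off small sets with
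few neighbors. The peeling follows Hassidim, Kelner, Nguyen and Onak~\cite{HKNO09}.

\Proofof{Lemma~\ref{lem:roots}}
Let $D=4ck$ and $L=\lceil(4ckD)^2\rceil=\Oh(k^4)$. Put all vertices of degree
greater than $D$ into $R$, and delete them. By Fact~\ref{fact:minor}, there are at
most $2cn/D=n/(2k)$ of them.

Call a nonempty set $X$ \emph{removable} if, in the current graph, it is connected,
has at most $L$ vertices, and has at most $|X|/(2k)$ neighbors outside itself. We
claim that a removable set exists whenever the current graph has $n'\ge1$ vertices.
Fact~\ref{fact:minor} gives a set $Y$ of at most $n'/(4kD)$ vertices whose removal
leaves components of size at most $L$. These components have at least $n'/2$
vertices in total, and at most $D|Y|\le n'/(4k)$ edges join them to $Y$. So some
component $X$ has at most $|X|/(2k)$ such edges, and is removable.

While vertices remain, we find a removable set $X$, add its outside neighbors to
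$R$, and delete both $X$ and these neighbors. The sets $X$ are disjoint, so this
adds at most $n/(2k)$ vertices to $R$. They are exactly the components of $G-R$.

To find the sets quickly, we keep a queue that initially holds all the remaining
vertices. When a vertex $v$ that has not been deleted leaves the queue, we enumerate
the connected sets of size at most $L$ that contain it. This takes constant time,
since all degrees are at most $D$. If one of the sets is removable, we process it as
above, which deletes $v$. We then enqueue every remaining neighbor of a newly deleted
vertex. A set can become removable only by losing a neighbor, so every removable set
always has a vertex in the queue. Hence the graph is empty once the queue is. Each
deleted vertex causes at most $D$ insertions, so the total time is $\Oh(n)$.
\QED

\end{document}
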